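\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Sp}{\mathrm{Sp}(1)}
\newcommand{\U}{\mathrm{U}(1)}

\begin{document}

\title{Positively curved manifolds with arbitrarily many small Hodge eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Gromov's Betti number theorem, a lower bound on the sectional curvature and an upper bound on the diameter control the dimension of the kernel of the Hodge Laplacian. A lower bound on the curvature operator, with the same diameter bound, also controls the number of eigenvalues below any given level. We prove that this spectral version of Gromov's theorem fails for sectional curvature: (i) $\CP^4$ carries metrics with $\sec\ge1$ that have arbitrarily many arbitrarily small eigenvalues in all the degrees $2,\dots,6$. (ii) Every sphere of dimension $n\ge8$ carries positively curved metrics of diameter at most one with the same property on $2$-forms. (iii) For $n\ge8$, a uniform bound on the number of small eigenvalues holds precisely in the degrees $0$, $1$, $n-1$ and $n$. The proof passes to the limit in the Hodge energies of a collapsing circle bundle. The limit energy does not see the twisting of the bundle, and it can be given any number of wells without loss of positive curvature.
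\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{Hodge Laplacian} $\Delta=d\delta+\delta d$ of a closed Riemannian manifold $M$ carries both topological and geometric information. Its kernel on $p$-forms has dimension $b_p(M)$, whatever the metric. Its positive eigenvalues depend on the metric, and the problem of bounding them from below goes back to Cheeger \cite{Che70}. We write $\N_p(M,\lambda)$ for the number of eigenvalues on $p$-forms in $[0,\lambda]$, counted with multiplicity, so that $\N_p(M,0)=b_p(M)$.

There are two classical ways to bound Betti numbers by curvature and diameter. The first is the Bochner technique, in the quantitative form developed by Li, Gallot, B\'erard and others \cite{Li80,Gal88,Ber88}. It bounds $\N_p(M,\lambda)$ for every $\lambda$, with no assumption on the volume. For functions and $1$-forms it needs a lower bound on the Ricci curvature, and for general $p$ it uses a lower bound on the \emph{curvature operator}. If that operator is at least the identity, then there are no eigenvalues at all below $n=\dim M$ in the degrees $1,\dots,n-1$ \cite{GM75}. The second way is Gromov's \cite{Gro81}. It needs only a lower bound on the \emph{sectional curvature}, but it is topological and gives no information for $\lambda>0$.

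Small positive eigenvalues do occur when manifolds collapse. Colbois and Courtois \cite{CC90} found them under two-sided curvature bounds, a setting later analyzed in depth by Lott \cite{Lot02}. There, the Bochner technique limits their number. Under a lower bound on the sectional curvature alone, Takahashi \cite{Tak02} and Lott \cite{Lot04} produced small eigenvalues by shrinking the orbits of a fixed group action, and the number so produced is fixed by the action. Ann\'e and Takahashi \cite{AT24,AT25} obtained any number of small eigenvalues with sectional curvature bounded below and unit volume, but the diameters of their examples tend to infinity. In the opposite direction, Lott conjectured that a lower volume bound, added to the curvature and diameter bounds, yields a uniform spectral gap \cite{Lot04}. Estimates for non-collapsed manifolds can be found in \cite{Lot18,HM24,BMT26}.

This leaves the volume-free question that lies between the two classical theorems: do a lower bound on the sectional curvature and an upper bound on the diameter control the \emph{number} of small eigenvalues? A positive answer would extend Gromov's theorem from the kernel to the low spectrum, and would remove the curvature operator from the eigenvalue estimates. We know of no earlier answer, even for positively curved manifolds.

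We show that the answer is negative. In brief, Theorem~\ref{thm:main} and Corollary~\ref{cor:degrees} say the following:
\begin{quote}
{\em For every $k$ and every $\lambda>0$ there is a metric on $\CP^4$ with $\sec\ge1$, such that $\N_p(\CP^4,\lambda)\ge k$ for all $2\le p\le6$. In every dimension $n\ge8$, the function $\N_p(\cdot,\lambda)$ is bounded on the class of closed $n$-manifolds with $\sec\ge0$ and $\diam\le1$ if and only if $p\in\{0,1,n-1,n\}$.}
\end{quote}
Thus, for $n\ge8$, the bound holds exactly in the degrees in which it already follows from a bound on the Ricci curvature. We do not settle the dimensions $5$, $6$ and $7$.

One step of our proof resembles the treatment of elastic energies on converging manifolds by Kupferman and Maor \cite{KM16}. They bound the limit energy from above by transplanting competitors from the limit manifold, along identifications whose distortion tends to zero. They find that the limit energy depends on the limit metric and ignores the torsion, which records the non-integrable structure of the approximating bodies. We pass to the limit in the Hodge energies of a circle bundle with shrinking fibers. The curvature of the bundle takes the place of the torsion. It disappears from the limit, and as a result the cohomology of $\CP^3$ becomes available for building test forms along a neck whose cross-section is the sphere $S^7$.

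The new ingredient is the geometry of that neck. The space $\CP^3$ fibers over $S^4$ with fiber $S^2$. If the base has size $b$ and the fiber has size $a\ll b$, then the squared $L^2$-norm of the generator of $H^2(\CP^3)$ is of order $b^4/a^2$. Both $a$ and $b$ increase along the neck, yet we show that positive sectional curvature allows $b^4/a^2$ to rise and fall, by huge factors, any number of times. Each rise and fall traps an eigenform.

The remaining tools are known. We shrink orbits as in Cheeger \cite{Che73}, with a parameter that depends on the radius. The use of a short circle to create small eigenvalues is due to Colbois and Courtois \cite{CC90}. Oscillating warping functions are familiar from examples with positive Ricci curvature, such as Perelman's \cite{Per97}, and the relation between wells of a weight and small eigenvalues is familiar from Witten's work \cite{Wit82}.

In Section~\ref{sec:settings} we fix notation and define a family of metrics. In Section~\ref{sec:curvature} we estimate their curvature. Section~\ref{sec:main} contains the main theorem and its proof, and Section~\ref{sec:discussion} collects some consequences and open questions.

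\section{Settings}
\label{sec:settings}

\subsection{Definitions and notations}

Closed manifolds are assumed connected, and $g_{S^m}$ is the unit round metric. The \emph{Rayleigh quotient} of a nonzero smooth form $\xi$ on a closed manifold $M$ is
\[
\Q_M[\xi]=\frac{\int_M\big(|d\xi|^2+|\delta\xi|^2\big)}{\int_M|\xi|^2}.
\]
We use five standard facts.
\begin{enumerate}
\item[(F1)] If $k$ nonzero $p$-forms have disjoint supports and Rayleigh quotients at most $\lambda$, then $\N_p(M,\lambda)\ge k$. This is the min-max principle.

\item[(F2)] If $M$ is orientable, then $\N_p=\N_{n-p}$. Moreover,
\begin{equation}
\label{eq:two_three}
\N_2(M,\lambda)\le b_2(M)+\N_1(M,\lambda)+\N_3(M,\lambda),
\end{equation}
because $\delta$ is injective on exact eigenforms and $d$ is injective on coexact ones.

\item[(F3)] If $\operatorname{Ric}\ge-(n-1)$ and $\diam M\le D$, then $\N_p(M,\lambda)\le C(n,D,\lambda)$ for $p\in\{0,1,n-1,n\}$. If the curvature operator is at least $-1$, then such a bound holds for all $p$. See \cite{Gal88,Ber88}.

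\item[(F4)] In a Riemannian submersion, the sectional curvature of a plane in the base is at least that of its horizontal lift \cite{ONe66}.

\item[(F5)] Consider a metric $dr^2+\sum_i\rho_i(r)^2g_{S^{m_i}}$, and let $E_i$ be the tangent space of the $i$-th sphere. The curvature operator acts on $\partial_r\wedge E_i$, on $E_i\wedge E_i$ and on $E_i\wedge E_j$, $i\neq j$, as multiplication by
\[
-\frac{\rho_i''}{\rho_i},\qquad \frac{1-(\rho_i')^2}{\rho_i^2},\qquad -\frac{\rho_i'\rho_j'}{\rho_i\rho_j},
\]
respectively. See \cite[Section 4.2.4]{Pet16}; the calculation is the same for any number of factors.
\end{enumerate}

\subsection{The Hopf fibrations}
\label{sec:hopf}

The unit quaternions $\Sp=S^3$ act on $S^7\subset\HH^2$ from the right. Let $i_1,i_2,i_3$ be the imaginary units, and let $\eta_1,\eta_2,\eta_3$ be the $1$-forms dual to the unit vector fields $x\mapsto xi_j$. Let $H$ be the common kernel of these forms, and $g_H$ the restriction of $g_{S^7}$ to $H$. With $\U=\{e^{i_1\theta}\}$ we have the fibrations
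\[
S^7\longrightarrow Z=S^7/\U=\CP^3\longrightarrow S^7/\Sp=S^4.
\]
The form $\eta_1$ is a connection form for the first of them, and $d\eta_1=2\Omega$, where $\Omega$ is the Fubini--Study form of $Z$. We do not distinguish between forms on $Z$ and their pullbacks.

Right multiplication by $i_1$ preserves $H$ and the plane spanned by $xi_2$ and $xi_3$. Hence
\[
\Omega=\omega+\zeta,\qquad \zeta=\pm\eta_2\wedge\eta_3,
\]
where $\omega=e^1\wedge e^2+e^3\wedge e^4$ in a suitable $g_H$-orthonormal coframe of $H$. Both summands descend to $Z$. The form $\nu=\frac12\omega\wedge\omega$ is the pullback of a volume form of $S^4$, so it is closed. Since $\Omega\wedge\Omega=2\nu+2\,\omega\wedge\zeta$ is closed as well,
\begin{equation}
\label{eq:closed}
d\Omega=0,\qquad d\nu=0,\qquad d(\omega\wedge\zeta)=0.
\end{equation}

\subsection{Profiles and the manifolds they define}
\label{sec:profiles}

The radial variable is $r\in[0,\pi/2]$, and we set
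\[
s=\sin r,\qquad t=\log s,\qquad u=\cot^2r=s^{-2}-1.
\]
A prime is a derivative in $r$ and a dot is a derivative in $t$. We prescribe the warping functions through their logarithmic slopes.

\begin{definition}
\label{def:profile}
A \textbf{profile} consists of a number $t_*<-32$ and smooth functions $\alpha,\beta:\R\to[0,1]$, such that:
\begin{enumerate}
\item $\beta=1$ for $t\le t_*$, $\dot\beta\le0$ on $[t_*,t_*+1]$, and $\beta=\frac9{10}$ on $[t_*+1,t_*+32]$.
\item $\alpha=0$ for $t\le t_*+31$, $0\le\dot\alpha\le1$ on $[t_*+31,t_*+32]$, and $\alpha=\frac45$ for $t\ge t_*+32$.
\item $\frac1{10}\le\beta\le\frac9{10}$ and $\dot\beta\le\frac9{100}$ for $t\ge t_*+32$.
\end{enumerate}
Its \textbf{warping functions} $b,\vp>0$ are determined by
\[
\dot b=\beta b,\quad b=s\ \text{ for }t\le t_*,\qquad\qquad
\dot\vp=\alpha\vp,\quad \vp=10\,b\ \text{ at }t=t_*+32.
\]
\end{definition}

We also set
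\begin{equation}
\label{eq:tau}
\tau=\frac{\vp}{\sqrt{b^2+\vp^2}},\qquad \sigma=\frac{b}{\sqrt{b^2+\vp^2}},\qquad a=\tau b=\sigma\vp,\qquad \mu=\tau^2\beta+\sigma^2\alpha.
\end{equation}
Then $\tau^2+\sigma^2=1$ and $\dot a=\mu a$.

Fix a profile and a parameter $\e>0$. We treat two cases side by side. They differ in the choice of an integer $l$ and a function $\psi$:
\begin{enumerate}
\item[(C)] $l=1$ and $\psi=\psi_\e=\cos r\,(1+\e^{-4}\cos^2r)^{-1/4}$.
\item[(S)] $l\ge0$ is arbitrary and $\psi=\cos r$.
\end{enumerate}

\paragraph{The first quotient}
Write the points of $S^{8+l}\subset\HH^2\times\R^{l+1}$ as $(x\sin r,z\cos r)$, with $x\in S^7$ and $z\in S^l$. On $P=S^{8+l}\times S^3$ consider the metric
\begin{equation}
\label{eq:gP}
g_P=dr^2+b^2g_{S^7}+\psi^2g_{S^l}+\vp^2g_{S^3}.
\end{equation}
It is smooth at $r=0$, since there $b=\sin r$, $\vp$ is constant, and $\psi$ is even and positive. It is smooth at $r=\pi/2$, since there $b$ and $\vp$ are smooth positive functions of $\sin r$, and $\psi$ is an odd smooth function of $\cos r$ with derivative one at zero.

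The group $\Sp$ acts freely and isometrically on $P$ by $(x,z,q)\cdot y=(xy,z,y^{-1}q)$. The map $(x,z,q)\mapsto(xq,z)$ identifies the quotient $Y=P/\Sp$ with $S^{8+l}$. Every orbit contains a point with $q=1$. At such a point, with $0<r<\pi/2$, let
\[
e_j=b^{-1}xi_j\in TS^7,\qquad f_j=-\vp^{-1}i_j\in TS^3,\qquad j=1,2,3.
\]
These vectors are $g_P$-orthonormal, and the orbit is tangent to the vectors $be_j+\vp f_j$. The horizontal space therefore has the orthonormal basis
\begin{equation}
\label{eq:basis}
\partial_r,\qquad h_1,\dots,h_4\in H,\qquad v_j=\tau e_j-\sigma f_j,\qquad \theta_1,\dots,\theta_l\in TS^l.
\end{equation}
The quotient map sends $v_j$ to $(\tau/b+\sigma/\vp)\,xi_j=a^{-1}xi_j$. Hence
\[
g_Y=dr^2+b^2g_H+a^2(\eta_1^2+\eta_2^2+\eta_3^2)+\psi^2g_{S^l}.
\]

\paragraph{The second quotient}
In Case (C), let $M_\e=Y/\U$, where $\U$ acts on $x$ from the right and rotates $z\in S^1$ with unit speed. This is the Hopf action on $S^9$, so $M_\e$ is diffeomorphic to $\CP^4$. In Case (S), let $M_\e=(Y\times S^1_\e)/\U$, where $S^1_\e$ is a circle of radius $\e$, and $\U$ acts on $x$ and rotates $S^1_\e$. Then $M_\e$ is diffeomorphic to $S^{8+l}$. In both cases the action is free and isometric, and $M_\e$ carries the quotient metric $g_\e$.

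Let
\[
g_r=b^2g_H+a^2(\eta_2^2+\eta_3^2),
\]
which is a metric on $Z$ for each $r\in(0,\pi/2)$. We define the open manifold $X$ by
\begin{align*}
\text{(C)}\quad X&=(0,\tfrac\pi2)\times Z, & g_X&=dr^2+g_r,\\
\text{(S)}\quad X&=(0,\tfrac\pi2)\times Z\times S^l, & g_X&=dr^2+g_r+\cos^2r\,g_{S^l}.
\end{align*}
It depends on the profile but not on $\e$. Taking the circle coordinate equal to $1$ in the second quotient, we identify the part of $M_\e$ where $0<r<\pi/2$ with the pullback to $X$ of the circle bundle $S^7\to Z$. We denote its projection by $\Pi$. On this part,
\begin{equation}
\label{eq:geps}
g_\e=\Pi^*g_X+c_\e^2\,\eta_1^2,\qquad
c_\e^{-2}=\begin{cases}a^{-2}+\psi_\e^{-2}&\text{in Case (C)},\\ a^{-2}+\e^{-2}&\text{in Case (S)}.\end{cases}
\end{equation}
As $\e\to0$,
\begin{equation}
\label{eq:chi}
\frac{c_\e}{\e}\to\chi\quad\text{in }C^1_{\rm loc}(0,\tfrac\pi2),\qquad
\chi=\begin{cases}\sqrt{\cos r}&\text{in Case (C)},\\ 1&\text{in Case (S)}.\end{cases}
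\end{equation}

\section{Curvature of the manifolds}
\label{sec:curvature}

The metric $g_P$ has planes of very negative curvature, spanned by a vector tangent to $S^7$ and a vector tangent to $S^3$. The point of this section is that horizontal planes have enough positive curvature from the spheres themselves to compensate. The estimate does not depend on the profile.

\begin{proposition}
\label{prop:curvature}
For every profile and every $\e>0$, the following holds:
\begin{enumerate}
\item In Case (C), $M_\e$ has $\sec\ge\frac1{20}$.
\item In Case (S), $M_\e$ has $\sec>0$ and $\diam M_\e\le\pi\sqrt{20}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that $Y$ has $\sec\ge\frac1{20}$. By continuity, it suffices to consider $0<r<\pi/2$. In Lemma~\ref{lem:diagonal} below we show that the quadratic form of the curvature operator of $P$, restricted to horizontal bivectors, is diagonal in the basis of wedge products of \eqref{eq:basis}. In Lemma~\ref{lem:entries} we show that the diagonal entries are at least $\frac1{20}$. Thus every horizontal plane has curvature at least $\frac1{20}$, and (F4) gives the claim.

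Part 1 follows by another application of (F4).

For Part 2, note that $Y\times S^1_\e$ is a Riemannian product, and that no nonzero horizontal vector is tangent to $S^1_\e$. Every horizontal plane therefore projects onto a plane in $TY$, and has positive curvature. By (F4), $M_\e$ has $\sec>0$. The projection of $Y\times\{1\}$ onto $M_\e$ is surjective and does not increase distances. By the Bonnet--Myers theorem, $\diam M_\e\le\diam Y\le\pi\sqrt{20}$.
\end{proof}

To state the lemmas, set
\[
A=\alpha(1-\alpha)-\dot\alpha,\qquad B=\beta(1-\beta)-\dot\beta,\qquad \gamma=\frac{d\log\psi}{d\log\cos r}.
\]
In Case (S), $\gamma=1$. In Case (C), $\gamma=1-\frac12\cos^2r/(\e^4+\cos^2r)$. In both cases $\frac12\le\gamma\le1$, and $\gamma$ is a non-increasing function of $\cos r$. Since $\psi'/\psi=-\gamma\tan r$,
\begin{equation}
\label{eq:psi}
-\frac{\psi''}{\psi}=\gamma+\Big(\gamma(1-\gamma)-\frac{d\gamma}{d\log\cos r}\Big)\tan^2r\ge\frac12.
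\end{equation}

\begin{lemma}
\label{lem:diagonal}
The quadratic form of the curvature operator of $P$, restricted to horizontal bivectors, is diagonal in the basis of wedge products of \eqref{eq:basis}. Its entries are
\begin{align*}
K(\partial_r,h_i)&=\beta+uB, & K(\partial_r,\theta_i)&=-\psi''/\psi,\\
K(\partial_r,v_i)&=\mu+u(\tau^2B+\sigma^2A), & K(h_i,\theta_j)&=\gamma\beta,\\
K(h_i,h_j)&=b^{-2}-\beta^2u, & K(v_i,\theta_j)&=\gamma\mu,\\
K(h_i,v_j)&=\tau^2b^{-2}-\beta\mu u, & K(\theta_i,\theta_j)&=1,\\
K(v_i,v_j)&=\tau^4b^{-2}+\sigma^4\vp^{-2}-\mu^2u. &&
\end{align*}
\end{lemma}

\begin{proof}
Let $E$, $F$ and $\Theta$ be the tangent spaces of the factors $S^7$, $S^3$ and $S^l$ in \eqref{eq:gP}. We have $b'/b=\beta\cot r$, hence $-b''/b=\beta+uB$. Likewise, $\vp'/\vp=\alpha\cot r$ and $-\vp''/\vp=\alpha+uA$. By (F5), the curvature operator of $P$ has the following eigenvalues:
\[
\begin{array}{llll}
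\partial_r\wedge E:&\beta+uB,\qquad & E\wedge F:&-\alpha\beta u,\\
\partial_r\wedge F:&\alpha+uA, & E\wedge\Theta:&\gamma\beta,\\
E\wedge E:&b^{-2}-\beta^2u, & F\wedge\Theta:&\gamma\alpha,\\
F\wedge F:&\vp^{-2}-\alpha^2u,\qquad & \partial_r\wedge\Theta:&-\psi''/\psi.
\end{array}
\]
The space $\Theta\wedge\Theta$ is nontrivial only in Case (S), where its eigenvalue is $1$.

The vectors $\partial_r,h_i,e_j,f_j,\theta_i$ form an orthonormal basis of $TP$, and all their wedge products are eigenvectors. Distinct vectors in \eqref{eq:basis} involve disjoint subsets of this basis. Wedge products of distinct pairs from \eqref{eq:basis} therefore involve disjoint sets of eigenvectors, so the form is diagonal.

The entries are found by expanding $v_j=\tau e_j-\sigma f_j$. For instance,
\begin{align*}
K(h_i,v_j)&=\tau^2(b^{-2}-\beta^2u)-\sigma^2\alpha\beta u,\\
K(v_i,v_j)&=\tau^4(b^{-2}-\beta^2u)-2\tau^2\sigma^2\alpha\beta u+\sigma^4(\vp^{-2}-\alpha^2u).
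\end{align*}
These agree with the statement because $\mu=\tau^2\beta+\sigma^2\alpha$. The entries $K(\partial_r,v_i)$ and $K(v_i,\theta_j)$ are averages, with weights $\tau^2$ and $\sigma^2$, of the corresponding eigenvalues for $E$ and $F$.
\end{proof}

\begin{lemma}
\label{lem:entries}
All the entries in Lemma~\ref{lem:diagonal} are at least $\frac1{20}$.
\end{lemma}

\begin{proof}
We begin with three inequalities for the warping functions:
\begin{align}
&b\le s\ \text{ everywhere},\qquad b\le s/20\ \text{ for }t\ge t_*+31,\label{eq:i1}\\
&\vp\ge10\,b\ \text{ for }t\le t_*+32,\label{eq:i2}\\
&\vp s\ge200\,b^2\ \text{ for }t\ge t_*+31.\label{eq:i3}
\end{align}
The slope of $\log(b/s)$ is $\beta-1\le0$, and it equals $-\frac1{10}$ on $[t_*+1,t_*+31]$. Since $e^3>20$, this gives \eqref{eq:i1}. The slope of $\log(\vp/b)$ is $\alpha-\beta<0$ for $t\le t_*+32$, which gives \eqref{eq:i2}. On $[t_*+31,t_*+32]$, \eqref{eq:i3} follows from \eqref{eq:i1} and \eqref{eq:i2}. It persists afterwards, because the slope of $\log(\vp s/b^2)$ is $\frac95-2\beta\ge0$.

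By \eqref{eq:i2}, $\tau^2\ge\frac{100}{101}$ for $t\le t_*+32$, so that $\mu\ge\tau^2\beta\ge\frac1{10}$ there. For $t\ge t_*+32$ we have $\mu\ge\min(\alpha,\beta)\ge\frac1{10}$. Thus $\beta,\mu\in[\frac1{10},1]$ everywhere. Together with \eqref{eq:psi} and $\gamma\ge\frac12$, this settles the entries that involve some $\theta_i$.

Next, consider the entries $K(\partial_r,h_i)$ and $K(\partial_r,v_i)$. By Definition~\ref{def:profile}, $B\ge0$ everywhere, and $A\ge0$ outside $[t_*+31,t_*+32]$. On that interval, $A\ge-1$, $B=\frac9{100}$ and $\tau^2\ge100\,\sigma^2$. Hence $\tau^2B+\sigma^2A\ge0$ everywhere, and both entries are at least $\frac1{10}$.

By \eqref{eq:i1}, $K(h_i,h_j)\ge s^{-2}-u=1$.

It remains to estimate $K(h_i,v_j)$ and $K(v_i,v_j)$. For $t\le t_*+31$ we have $\alpha=0$ and $\mu=\tau^2\beta$, so
\[
K(h_i,v_j)=\tau^2(b^{-2}-\beta^2u)\ge\tau^2,\qquad K(v_i,v_j)\ge\tau^4(b^{-2}-\beta^2u)\ge\tau^4,
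\]
and $\tau^4>\frac12$. For $t\ge t_*+31$, \eqref{eq:tau}, \eqref{eq:i1} and \eqref{eq:i3} give
\[
\frac{b^2}{\tau^2}=b^2+\frac{b^4}{\vp^2}\le s^2,\qquad
\frac{\tau^4}{b^2}+\frac{\sigma^4}{\vp^2}=\frac{\tau^6+\sigma^6}{a^2}\ge\frac1{4b^2}\ge\frac1{s^2}.
\]
Both entries are then at least $s^{-2}-u=1$.
\end{proof}

\section{Small eigenvalues of the collapsing manifolds}
\label{sec:main}

For a nonzero, smooth, compactly supported form $\xi$ on $X$, define the \emph{limit quotient}
\[
\Q_0[\xi]=\frac{\int_X\big(|d\xi|^2+\chi^{-2}|\delta(\chi\xi)|^2\big)\,\chi}{\int_X|\xi|^2\,\chi},
\]
where $\chi$ is given by \eqref{eq:chi}. In Section~\ref{sec:theorem} we state the main theorem and reduce it to properties of $\Q_0$. These properties are proved in Section~\ref{sec:limit}.

\subsection{The main theorem}
\label{sec:theorem}

\begin{theorem}
\label{thm:main}
Let $k\in\mathbb N$, $\lambda>0$ and $n\ge8$. Then the following holds:
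\begin{enumerate}
\item $\CP^4$ has a metric with $\sec\ge1$, such that $\N_p(\CP^4,\lambda)\ge k$ for all $2\le p\le6$.
\item $S^n$ has a metric with $\sec>0$ and $\diam\le1$, such that $\N_p(S^n,\lambda)\ge k$ for all $p\in\{2,3,4,n-4,n-3,n-2\}$.
\item $M=\CP^4\times T^{n-8}$ has a metric with $\sec\ge0$ and $\diam\le1$, such that $\N_p(M,\lambda)\ge k$ for all $2\le p\le n-2$.
\end{enumerate}
\end{theorem}

The Betti numbers of these manifolds do not depend on $k$. An equivalent statement is therefore that the $k$-th \emph{positive} eigenvalue can be made arbitrarily small.

\begin{proof}
We may assume that $\lambda\le1$. We prove Parts 1 and 2 together, using Case (C) for the former, and Case (S) with $l=n-8$ for the latter. Let $C_1$ be the bound in (F3) for $\N_1(\cdot,1)$, in the relevant dimension and with $D=\pi$. Set
\[
k'=k+1+\lceil C_1\rceil,\qquad \lambda'=\frac{\lambda}{20\pi^2}.
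\]

By Proposition~\ref{prop:wells} there is a profile such that, for each $p\in\{2,4\}$, $X$ carries $k'$ compactly supported $p$-forms with disjoint supports and $\Q_0<\lambda'$. Fix this profile. By Proposition~\ref{prop:limit}, for small $\e$ the pullbacks of these finitely many forms satisfy $\Q_{M_\e}<\lambda'$. By (F1),
\[
\N_2(M_\e,\lambda')\ge k',\qquad \N_4(M_\e,\lambda')\ge k'.
\]

Let $M$ be $M_\e$ with its metric divided by $20$ in Case (C), and by $20\pi^2$ in Case (S). By Proposition~\ref{prop:curvature}, $M$ satisfies the required bounds on curvature and diameter. In both cases $\diam M\le\pi$. The eigenvalues are multiplied by at most $20\pi^2$, so $\N_2(M,\lambda)$ and $\N_4(M,\lambda)$ are at least $k'$. Since $b_2(M)\le1$, \eqref{eq:two_three} gives
\[
\N_3(M,\lambda)\ge k'-1-C_1\ge k.
\]
The other degrees follow from $\N_p=\N_{\dim M-p}$.

For Part 3, apply Part 1 with $\lambda/(4\pi^2)$ in place of $\lambda$, and divide the metric by $4\pi^2$. The diameter is then at most $\frac12$. Take the product with a flat torus of diameter at most $\frac12$. Every $p\in[2,n-2]$ can be written as $p'+p''$, with $2\le p'\le6$ and $0\le p''\le n-8$. The wedge product of an eigenform of degree $p'$ on $\CP^4$ with a nonzero parallel $p''$-form on the torus is an eigenform with the same eigenvalue.
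\end{proof}

\begin{corollary}
\label{cor:degrees}
Let $n\ge8$, $0\le p\le n$ and $\lambda>0$. The function $\N_p(\cdot,\lambda)$ is bounded on the class of closed $n$-manifolds with $\sec\ge0$ and $\diam\le1$ if and only if $p\in\{0,1,n-1,n\}$. The same is true with $\sec\ge-1$ in place of $\sec\ge0$.
\end{corollary}

\begin{proof}
Combine Part 3 of Theorem~\ref{thm:main} with (F3).
\end{proof}

\subsection{The limit energy}
\label{sec:limit}

\begin{proposition}[Transplantation]
\label{prop:limit}
Fix a profile, and let $\xi$ be a nonzero, smooth, compactly supported form on $X$. Then
\[
\lim_{\e\to0}\Q_{M_\e}[\Pi^*\xi]=\Q_0[\xi].
\]
\end{proposition}

\begin{proof}
Extended by zero, $\Pi^*\xi$ is a smooth form on $M_\e$. By \eqref{eq:geps}, $\Pi$ is a Riemannian submersion with fibers of length $2\pi c_\e$, and $c_\e\eta_1$ is a vertical $1$-form of unit length. Hence $|\Pi^*\xi|=|\xi|$, $|d\Pi^*\xi|=|d\xi|$, and
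\[
*\,\Pi^*\xi=\pm\,\eta_1\wedge\Pi^*(c_\e*\xi).
\]
Differentiating, and using $d\eta_1=2\Omega$,
\[
d*\Pi^*\xi=\pm\Big(\Pi^*(2c_\e\,\Omega\wedge*\xi)-\eta_1\wedge\Pi^*d(c_\e*\xi)\Big).
\]
The two terms are orthogonal. Integrating over the fibers, we obtain
\begin{equation}
\label{eq:exact}
\Q_{M_\e}[\Pi^*\xi]=\frac{\int_X\big(|d\xi|^2+c_\e^{-2}|\delta(c_\e\xi)|^2+4c_\e^2\,|\Omega\wedge*\xi|^2\big)\,c_\e}{\int_X|\xi|^2\,c_\e}.
\end{equation}
Divide the numerator and the denominator by $\e$, and apply \eqref{eq:chi} on the support of $\xi$. The term that contains the curvature $\Omega$ of the bundle is $O(\e^2)$. The other terms converge to those of $\Q_0[\xi]$.
\end{proof}

We now restrict $\Q_0$ to two families of forms. Let $*_r$ be the Hodge star of $(Z,g_r)$, oriented by $\nu\wedge\zeta$, and define
\[
w=\frac{b^4}{a^2}+2a^2,\qquad \Xi=\frac{*_r\Omega}{w},\qquad
m=\begin{cases}\sqrt{\cos r}&\text{in Case (C)},\\ \cos^lr&\text{in Case (S)}.\end{cases}
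\]
We regard $\Omega$ and $\Xi$ as forms on $X$, of degrees $2$ and $4$.

\begin{proposition}[Reduction to one dimension]
\label{prop:1d}
There is a function $V$ of $r$, with $0\le V\le32\,\tau^4/s^2$, such that for every nonzero $f\in C_c^\infty(0,\pi/2)$,
\[
\Q_0[f\Omega]=\frac{\int(f')^2\,w\,m\,dr}{\int f^2\,w\,m\,dr},\qquad
\Q_0[f\Xi]=\frac{\int\big((f')^2+Vf^2\big)\,w^{-1}m\,dr}{\int f^2\,w^{-1}m\,dr}.
\]
\end{proposition}

\begin{proof}
The volume form of $g_r$ is $a^2b^4\,\nu\wedge\zeta$, and
\[
|\zeta|^2=\frac1{a^4},\qquad|\omega|^2=\frac2{b^4},\qquad *_r\zeta=\frac{b^4}{a^2}\,\nu,\qquad *_r\omega=a^2\,\omega\wedge\zeta.
\]
It follows that
\begin{equation}
\label{eq:norms}
a^2b^4|\Omega|^2=w,\qquad a^2b^4|\Xi|^2=w^{-1},
\end{equation}
and that
\[
\Xi=\nu+\kappa\,(\omega\wedge\zeta-2\nu),\qquad \kappa=\frac{a^2}{w}=\frac{\tau^4}{1+2\tau^4}.
\]
By \eqref{eq:closed}, for each fixed $r$ the forms $\Omega$, $*_r\Omega=w\,\Xi$, $\Xi$ and $*_r\Xi=w^{-1}\Omega$ are closed on $Z$.

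Let $\xi$ be $f\Omega$ or $f\Xi$. The form $*(\chi\xi)$ is the wedge product of a function of $r$, of $dr$, of one of these closed forms and, in Case (S), of the volume form of $S^l$. It is therefore closed, that is, $\delta(\chi\xi)=0$. The measure in the definition of $\Q_0$ is $a^2b^4\,m\,dr$ times a fixed measure on the other factors of $X$. Since $d(f\Omega)=f'\,dr\wedge\Omega$, the first formula follows from \eqref{eq:norms}.

For the second formula,
\[
d(f\Xi)=dr\wedge\big(f'\,\Xi+f\kappa'\,(\omega\wedge\zeta-2\nu)\big).
\]
The two terms are pointwise orthogonal, because $(\omega\wedge\zeta-2\nu)\wedge\Omega=0$. Moreover,
\[
a^2b^4\,|\omega\wedge\zeta-2\nu|^2=\frac2{a^2}+\frac{4a^2}{b^4}=\frac{2w}{b^4}.
\]
This gives the formula, with
\[
V=\frac{2(\kappa')^2w^2}{b^4}=\frac{32\,\tau^2(\tau')^2}{(1+2\tau^4)^2},
\]
where we used $w=b^2(1+2\tau^4)/\tau^2$. Finally, $\tau=a/b$, so $|\tau'/\tau|=|\mu-\beta|\cot r\le1/s$.
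\end{proof}

It remains to choose a profile for which the weights $w$ and $w^{-1}$ have many wells. Cutting off a function at distance $e^t$ from $r=0$ is expensive when $t$ is very negative, so the wells have to become deeper as they approach $r=0$. This is possible because the logarithmic slope of $w$ can be made larger than $1$, and also smaller than $-1$.

\begin{proposition}[Many wells]
\label{prop:wells}
For every $k\in\mathbb N$ and $\lambda>0$ there are a profile and nonzero functions $f_1,\dots,f_{2k}\in C_c^\infty(0,\pi/2)$, such that functions with distinct indices of the same parity have disjoint supports, and
\[
\Q_0[f_j\Omega]<\lambda\quad\text{for even }j,\qquad\qquad \Q_0[f_j\Xi]<\lambda\quad\text{for odd }j.
\]
\end{proposition}

\begin{proof}
Let $T\ge1$ be a parameter. In this proof, $C$ denotes positive constants that depend only on $l$. Set
\[
J=2k+1,\qquad t_j=-21^jT\quad(0\le j\le J),\qquad t_*=21\,t_J-60.
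\]
Choose a profile with $\beta=\frac9{10}$ on $[t_*+1,t_J]$ and on $[t_0,\infty)$, and such that for $0\le j<J$,
\[
\beta=\begin{cases}\frac9{10}&\text{on }[t_{j+1}+10,\,t_j],\ j\text{ even},\\[2pt] \frac1{10}&\text{on }[t_{j+1}+10,\,t_j],\ j\text{ odd}.\end{cases}
\]
The intervals $[t_{j+1},t_{j+1}+10]$ are long enough for smooth monotone transitions with $\dot\beta\le\frac9{100}$.

First, we check that the fiber $S^2$ is small. The function $\log(\vp/b)$ equals $\log10$ at $t_*+32$. Its slope is $-\frac1{10}$ on $[t_*+32,t_J]$, an interval of length $20|t_J|+28$, and is at most $1$ afterwards. For $t_J\le t\le0$ we thus have
\begin{equation}
\label{eq:small_tau}
\tau\le\frac\vp b\le10\,e^{-2|t_J|-2.8}\,e^{|t_J|}\le e^{t_J}.
\end{equation}
On this range, $s\ge e^{t_J}$, hence
\begin{equation}
\label{eq:V}
V\le32\,e^{2t_J}\le32\,e^{-2T}.
\end{equation}
Let $W=\log(b^4/\vp^2)$. By \eqref{eq:tau}, $w=e^W(1+2\tau^4)/\sigma^2$. By \eqref{eq:small_tau}, $\tau^2\le\frac12$, and therefore
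\begin{equation}
\label{eq:wW}
e^W\le w\le3\,e^W\qquad\text{for }t_J\le t\le0.
\end{equation}

Second, we estimate the oscillation of $W$. On $[t_J,0]$ we have $\dot W=4\beta-\frac85$, so $|\dot W|\le2$. On $[t_{j+1}+10,t_j]$, the slope $\dot W$ is $2$ for even $j$ and $-\frac65$ for odd $j$. Since $t_j-t_{j+1}=20|t_j|$,
\[
(-1)^j\big(W(t_j)-W(t_{j+1})\big)\ge\tfrac65\big(20|t_j|-10\big)-20=24|t_j|-32.
\]
On the other hand, $|t_j|+|t_{j+1}|=22|t_j|$. Applying these relations to $j$ and to $j-1$, we find that for $1\le j\le2k$ and $i=j\pm1$,
\begin{equation}
\label{eq:depth}
(-1)^j\big(W(t_j)-W(t_i)\big)\ge|t_i|+|t_j|+2T-32.
\end{equation}

Third, we define the test functions. For $1\le j\le2k$, let $f_j$ be a smooth function of $t$ with compact support in $(t_{j+1},t_{j-1})$, equal to $1$ on $[t_{j+1}+1,t_{j-1}-1]$, and with $|\dot f_j|\le2$. The supports are disjoint for distinct indices of the same parity. Let $w_j=w$ for even $j$, and $w_j=w^{-1}$ for odd $j$.

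We have $dr=\tan r\,dt$ and $f_j'=\dot f_j\cot r$. For $t\le-1$, both $m$ and $e^{-t}\tan r$ lie between $C^{-1}$ and $C$. The derivative $\dot f_j$ vanishes except within unit distance of $t_{j-1}$ and $t_{j+1}$, and $f_j=1$ on $[t_j-1,t_j+1]$. Using \eqref{eq:wW} and $|\dot W|\le2$, we obtain
\begin{align*}
\int(f_j')^2\,w_j\,m\,dr&\le C\sum_{i=j\pm1}\exp\big((-1)^jW(t_i)+|t_i|\big),\\
\int f_j^2\,w_j\,m\,dr&\ge C^{-1}\exp\big((-1)^jW(t_j)-|t_j|\big).
\end{align*}
By \eqref{eq:depth}, the ratio of the first integral to the second is at most $Ce^{-2T}$. By Proposition~\ref{prop:1d} and \eqref{eq:V}, all the quotients in the statement are at most $Ce^{-2T}$. This is less than $\lambda$ once $T$ is large enough.
\end{proof}

\section{Discussion}
\label{sec:discussion}

We have shown that a lower bound on the sectional curvature, together with a diameter bound, does not control the number of small eigenvalues of the Hodge Laplacian. The small eigenvalues in our examples are not accounted for by topology: the manifold is fixed, and all the test forms live on a single neck, along which the cross-section does not change its diffeomorphism type.

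\paragraph{The role of the short circle}
The form $\Omega=\frac12d\eta_1$ is exact on the cross-section $S^7$. Its primitive has pointwise norm $1/(2c_\e)$, however, and so this exactness is invisible in the limit $\e\to0$. In \eqref{eq:exact}, the only trace of it is a term of order $\e^2$. This is the counterpart of the disappearance of the torsion in \cite{KM16}. The order of the choices matters: the profile is fixed first, and $\e$ is then taken small in terms of the profile. Proposition~\ref{prop:curvature} allows this because it is uniform in both.

\paragraph{Heat traces}
For every $\vartheta>0$, the trace of $e^{-\vartheta\Delta}$ on $p$-forms is at least $e^{-\vartheta\lambda}\N_p(M,\lambda)$. By Theorem~\ref{thm:main}, this trace is unbounded on $2$-forms over the metrics on $\CP^4$ with $\sec\ge1$. Consequently, Gromov's theorem cannot be proved by bounding such a heat trace in terms of dimension, sectional curvature and diameter. By (F3), the lowest eigenvalue of the curvature operator is not bounded below on our examples.

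\paragraph{Spectral convergence}
In Case (C), the level sets of $r$ have diameter at most $\pi\max b\le\pi e^{(t_*+1)/10}$. As $T\to\infty$, the manifolds therefore converge to an interval in the Gromov--Hausdorff sense. For functions, measured convergence under a lower Ricci bound implies that the eigenvalues converge to those of an operator with discrete spectrum \cite{CC00}. If we also let $k\to\infty$, we obtain a sequence with $\sec\ge1$ along which every individual eigenvalue on $2$-forms tends to zero. No limit operator with compact resolvent can describe such a sequence. Since the examples collapse, they have no bearing on Lott's conjecture in \cite{Lot04}, which assumes a lower volume bound.

\paragraph{Open questions}
\begin{enumerate}
\item What happens in dimensions $5$, $6$ and $7$? For $n\le4$, the number of small eigenvalues is bounded in every degree. This follows from (F3), except for $2$-forms in dimension four, where one adds \eqref{eq:two_three} and Gromov's theorem. Our construction needs the fibration $\CP^3\to S^4$, a radial direction and a circle, which gives eight dimensions.

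\item Can the metrics on spheres be chosen with $\sec\ge1$? Part 2 of Theorem~\ref{thm:main} gives positive curvature and bounded diameter, but no uniform positive lower bound on the curvature.

\item How fast can the number of small eigenvalues grow as the volume tends to zero? The length scales in Proposition~\ref{prop:wells} are doubly exponentially small in $k$. It would be interesting to know whether, for $\sec\ge-1$ and $\diam\le1$, the count $\N_p(M,1)$ is at most of order $\log\log(1/\operatorname{Vol}M)$ for small volume.
\end{enumerate}

\begin{thebibliography}{BMT26}
\footnotesize

\bibitem[AT24]{AT24} C.~Ann\'e and J.~Takahashi, \emph{Small eigenvalues of the rough and Hodge Laplacians under fixed volume}, Ann. Fac. Sci. Toulouse Math. \textbf{33} (2024).

\bibitem[AT25]{AT25} C.~Ann\'e and J.~Takahashi, \emph{Small eigenvalues of the Hodge-Laplacian with sectional curvature bounded below}, arXiv:2506.11579.

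\bibitem[B\'er88]{Ber88} P.~B\'erard, \emph{From vanishing theorems to estimating theorems: the Bochner technique revisited}, Bull. Amer. Math. Soc. \textbf{19} (1988), 371--406.

\bibitem[BMT26]{BMT26} A.~Bhattacharya, S.~Maity and A.~Tiwari, \emph{Eigenvalue estimates of the Hodge Laplacian under lower Ricci curvature bound}, arXiv:2602.11913.

\bibitem[CC90]{CC90} B.~Colbois and G.~Courtois, \emph{A note on the first nonzero eigenvalue of the Laplacian acting on $p$-forms}, Manuscripta Math. \textbf{68} (1990), 143--160.

\bibitem[CC00]{CC00} J.~Cheeger and T.~H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. III}, J. Differential Geom. \textbf{54} (2000), 37--74.

\bibitem[Che70]{Che70} J.~Cheeger, \emph{A lower bound for the smallest eigenvalue of the Laplacian}, Problems in Analysis, Princeton Univ. Press, 1970, 195--199.

\bibitem[Che73]{Che73} J.~Cheeger, \emph{Some examples of manifolds of nonnegative curvature}, J. Differential Geom. \textbf{8} (1973), 623--628.

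\bibitem[Gal88]{Gal88} S.~Gallot, \emph{In\'egalit\'es isop\'erim\'etriques et analytiques sur les vari\'et\'es riemanniennes}, Ast\'erisque \textbf{163--164} (1988), 31--91.

\bibitem[GM75]{GM75} S.~Gallot and D.~Meyer, \emph{Op\'erateur de courbure et laplacien des formes diff\'erentielles d'une vari\'et\'e riemannienne}, J. Math. Pures Appl. \textbf{54} (1975), 259--284.

\bibitem[Gro81]{Gro81} M.~Gromov, \emph{Curvature, diameter and Betti numbers}, Comment. Math. Helv. \textbf{56} (1981), 179--195.

\bibitem[HM24]{HM24} S.~Honda and A.~Mondino, \emph{Poincar\'e inequality for one forms on four manifolds with bounded Ricci curvature}, arXiv:2405.19168.

\bibitem[KM16]{KM16} R.~Kupferman and C.~Maor, \emph{Limits of elastic models of converging Riemannian manifolds}, Calc. Var. Partial Differential Equations \textbf{55} (2016).

\bibitem[Li80]{Li80} P.~Li, \emph{On the Sobolev constant and the $p$-spectrum of a compact Riemannian manifold}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13} (1980), 451--468.

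\bibitem[Lot02]{Lot02} J.~Lott, \emph{Collapsing and the differential form Laplacian: the case of a smooth limit space}, Duke Math. J. \textbf{114} (2002), 267--306.

\bibitem[Lot04]{Lot04} J.~Lott, \emph{Remark about the spectrum of the $p$-form Laplacian under a collapse with curvature bounded below}, Proc. Amer. Math. Soc. \textbf{132} (2004), 911--918.

\bibitem[Lot18]{Lot18} J.~Lott, \emph{Eigenvalue estimates and differential form Laplacians on Alexandrov spaces}, Math. Ann. \textbf{371} (2018); arXiv:1705.08400.

\bibitem[O'N66]{ONe66} B.~O'Neill, \emph{The fundamental equations of a submersion}, Michigan Math. J. \textbf{13} (1966), 459--469.

\bibitem[Per97]{Per97} G.~Perelman, \emph{A complete Riemannian manifold of positive Ricci curvature with Euclidean volume growth and nonunique asymptotic cone}, Comparison Geometry, MSRI Publ. \textbf{30}, Cambridge Univ. Press, 1997, 165--166.

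\bibitem[Pet16]{Pet16} P.~Petersen, \emph{Riemannian Geometry}, 3rd ed., Springer, 2016.

\bibitem[Tak02]{Tak02} J.~Takahashi, \emph{Small eigenvalues on $p$-forms for collapsings of the even-dimensional spheres}, Manuscripta Math. \textbf{109} (2002), 63--71.

\bibitem[Wit82]{Wit82} E.~Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. \textbf{17} (1982), 661--692.

\end{thebibliography}

\end{document}
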